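\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[colorlinks, citecolor=red, linkcolor=blue, urlcolor=black]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sym}{\operatorname{S}}
\newcommand{\Alt}{\operatorname{A}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title{Witt vectors and the essential dimension of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The essential dimension $\ed_k(\Sym_n)$ counts the parameters that remain when the general polynomial of degree $n$ over a field $k$ is simplified as far as possible by a Tschirnhaus transformation. The classical upper bound, for $n \geqslant 5$, is $n-3$. Edens and Reichstein lowered it to $n-4$ for infinitely many $n$ in each prime characteristic. We prove that
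$\ed_k(\Sym_n) \leqslant n - 2 - \lfloor \log_{2p} n \rfloor$
for every field $k$ of characteristic $p > 0$ and every $n \geqslant 5$. In particular, $n - \ed_k(\Sym_n)$ tends to infinity with $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field and let $a_1, \ldots, a_n$ be independent variables. A Tschirnhaus transformation can turn $t^n + a_1 t^{n-1} + \ldots + a_n$ into a polynomial with fewer than $n$ algebraically independent coefficients. The least number that can be reached is $\ed_k(\Sym_n)$, the essential dimension of the symmetric group. We recall the definition in Section~\ref{sect.prelim} and refer to~\cite{merkurjev} for a survey.

The problem of computing this number has its roots in the work of Klein~\cite{klein}. Buhler and Reichstein~\cite{br} gave it its modern form and showed that
\begin{equation} \label{e.br}
\lfloor n/2 \rfloor \leqslant \ed_k(\Sym_n) \leqslant n-3 \qquad (n \geqslant 5)
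\end{equation}
in characteristic $0$. The upper bound holds over every field, and the lower bound holds if $\Char(k) \neq 2$; see~\cite{er}. In characteristic $2$ one has the lower bound $\lfloor n/3 \rfloor$; see~\cite{rshukla}. In characteristic $0$ the upper bound is attained for $n = 5, 6$ and, by a theorem of Duncan~\cite{duncan}, for $n = 7$. It is expected to be attained for all $n \geqslant 5$.

Edens and Reichstein~\cite{er} discovered that this fails in characteristic $p > 0$. For odd $p$ they proved that $\ed_k(\Sym_n) \leqslant n-4$ if $p$ divides $n$ and $n$ has at least four non-zero binary digits, assuming that $\mathbb F_{p^2} \subset k$ when there are exactly four. The published version of their paper also gives the bound $n-4$ for infinitely many $n$ when $p = 2$. We are not aware of an earlier bound below $n-4$ over any field. For resolvent degree, where auxiliary field extensions are allowed, Reichstein and Scavia~\cite{rscavia} recently proved the bound $n - \sqrt{n}$ over $\mathbb C$, but this gives no upper bound on essential dimension.

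We show that in every prime characteristic the difference $n - \ed_k(\Sym_n)$ tends to infinity. No arithmetic condition on $n$ and no further condition on $k$ is needed. For a fixed prime $p$, define integers $d_m$ by $d_1 = 0$ and $d_{m+1} = p(2d_m + 1)$. Explicitly,
\begin{equation} \label{e.dm}
d_m = p + 2p^2 + 4p^3 + \ldots + 2^{m-2}p^{m-1} = p \cdot \frac{(2p)^{m-1} - 1}{2p-1} .
\end{equation}

\begin{theorem} \label{thm.main}
Let $k$ be a field of characteristic $p > 0$.

\smallskip
(a) If $m \geqslant 3$ and $n \geqslant d_m + 2$, then $\ed_k(\Sym_n) \leqslant n - m - 1$.

\smallskip
(b) For every $n \geqslant 5$, we have $\ed_k(\Sym_n) \leqslant n - 2 - \lfloor \log_{2p} n \rfloor$.
\end{theorem}

\begin{remark} \label{rem.main}
(a) The first cases of Theorem~\ref{thm.main}(a) are as follows.
\[
\begin{array}{c|c|c|c|c}
\text{bound} & \text{valid for all $n \geqslant$} & p = 2 & p = 3 & p = 5 \\ \hline
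n-4 & 2p^2 + p + 2 & 12 & 23 & 57 \\
n-5 & 4p^3 + 2p^2 + p + 2 & 44 & 131 & 557 \\
n-6 & 8p^4 + 4p^3 + 2p^2 + p + 2 & 172 & 779 & 5557
\end{array}
\]
Thus in a given prime characteristic $\ed_k(\Sym_n) = n-3$ for only finitely many $n$. Theorem~\ref{thm.main} contains the theorem of~\cite{er} for $n \geqslant 2p^2 + p + 2$. It does not recover the finitely many cases of that theorem below this threshold, such as $n = 15$ over $\mathbb F_9$.

\smallskip
(b) Essential dimension does not increase on passing to a subgroup. Hence the same bounds hold for the alternating group $\Alt_n$. For the same reason $\ed_k(\Sym_n)$ is non-decreasing in $n$, so in prime characteristic $\ed_k(\Sym_{n+1}) = \ed_k(\Sym_n)$ for infinitely many $n$.

\smallskip
(c) We do not determine the order of growth of $n - \ed_k(\Sym_n)$, and we prove nothing in characteristic $0$. Remark~\ref{rem.limit} explains why our equations give only a logarithmic saving.
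\end{remark}

As in~\cite{er}, we map $\mathbb A^n$ equivariantly into a cone defined by symmetric polynomials and then take a quotient. The cone used there is a quadric, and the map comes from Springer's theorem. Our cone $X_m$ has codimension $m$ and is defined by the equation $[x_1] + \ldots + [x_n] = 0$ in Witt vectors of length $m$. We solve this equation one Witt component at a time, using a Frobenius substitution to make each step linear. Inseparable substitutions of this general kind are familiar from Shioda's work on Fermat surfaces~\cite{shioda}.

Section~\ref{sect.prelim} recalls what we need about essential dimension, and Section~\ref{sect.witt} introduces $X_m$. The equivariant map $\mathbb A^n \dashrightarrow X_m$ is constructed in Section~\ref{sect.reduction}. Theorem~\ref{thm.main} is deduced in Section~\ref{sect.conclusion}.

\section{Preliminaries on essential dimension}
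\label{sect.prelim}

Let $G$ be a finite group. Varieties, actions and rational maps are defined over $k$ unless we say otherwise. An action of $G$ on an absolutely irreducible variety is generically free if and only if it is faithful. If $X$ is such a faithful $G$-variety, a {\em compression} of $X$ is a dominant $G$-equivariant rational map $X \dashrightarrow Y$ to another faithful $G$-variety. One writes $\ed_k(X; G)$ for the least possible value of $\dim(Y)$.

We will use only the following fact about $\ed_k(G)$. The reader may take it as the definition.

\begin{proposition} \label{prop.prelim}
Let $V$ be a faithful finite-dimensional linear representation of $G$ over $k$, viewed as an affine space. Then $\ed_k(V; G)$ is independent of $V$ and equals $\ed_k(G)$.
\end{proposition}

\begin{proof}
This is~\cite[Theorem 3.1]{br} in characteristic $0$. For an arbitrary field, see~\cite[Proposition 4.11]{bf} or~\cite[Propositions 3.1 and 3.11]{merkurjev}.
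\end{proof}

We will apply Proposition~\ref{prop.prelim} to the action of $\Sym_n$ on $\mathbb A^n$ by permutation of the coordinates.

\section{Preliminaries on Witt vectors and the cone $X_m$}
\label{sect.witt}

For a commutative ring $A$, let $W(A)$ be the ring of $p$-typical Witt vectors $a = (a_0, a_1, \ldots)$ with components in $A$. A ring homomorphism $A \to B$, applied to each component, gives a ring homomorphism $W(A) \to W(B)$. For $c \in A$, write $[c] = (c, 0, 0, \ldots)$. We use the following standard facts; see~\cite[Chapter II, \S 6]{serre}.

\begin{itemize}
\item[(W1)] For each $j \geqslant 0$, the map $a \mapsto \sum_{r=0}^{j} p^r a_r^{p^{j-r}}$ is a ring homomorphism $W(A) \to A$. In particular, so is $a \mapsto a_0$.

\smallskip
\item[(W2)] We have $[c] \cdot a = (c a_0, c^p a_1, c^{p^2} a_2, \ldots)$ and $a = [a_0] + (0, a_1, a_2, \ldots)$.

\smallskip
\item[(W3)] If $A$ is an $\mathbb F_p$-algebra, then $p \cdot a = (0, a_0^p, a_1^p, \ldots)$.

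\smallskip
\item[(W4)] If $F$ is a perfect field of characteristic $p$, then $W(F)$ is a discrete valuation ring with uniformizer $p$ and residue field $F$. The ideal $p^j W(F)$ consists of the vectors with $a_0 = \ldots = a_{j-1} = 0$.
\end{itemize}

Define polynomials $w_0, w_1, \ldots \in \mathbb Z[x_1, \ldots, x_n]$ by the identity
\begin{equation} \label{e.w}
[x_1] + \ldots + [x_n] = (w_0, w_1, w_2, \ldots)
\end{equation}
in $W(\mathbb Z[x_1, \ldots, x_n])$. By (W1),
\begin{equation} \label{e.ghost}
w_0^{p^j} + p \, w_1^{p^{j-1}} + \ldots + p^j w_j = x_1^{p^j} + \ldots + x_n^{p^j} .
\end{equation}
Induction on $j$ shows that $w_j$ is symmetric and homogeneous of degree $p^j$. Over a field $k$ of characteristic $p$, set
\[ X_m := \{ \, x \in \mathbb A^n \mid w_0(x) = w_1(x) = \ldots = w_{m-1}(x) = 0 \, \} . \]
This is an $\Sym_n$-invariant cone. By (W4), a point $(\alpha_1, \ldots, \alpha_n)$ with coordinates in a perfect field $\Omega$ lies on $X_m$ if and only if
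\begin{equation} \label{e.criterion}
[\alpha_1] + \ldots + [\alpha_n] \in p^m W(\Omega).
\end{equation}

Let $s_i$ be the elementary symmetric polynomial of degree $i$ in $x_1, \ldots, x_n$.

\begin{lemma} \label{lem.Xm}
Assume that $p^{m-1} \leqslant n$.

\smallskip
(a) If $0 \leqslant j \leqslant m-1$ and $q = p^j$, then $w_j - (-1)^{q-1} s_q \in \mathbb Z[s_1, \ldots, s_{q-1}]$.

\smallskip
(b) $\dim(X_m) = n - m$.
\end{lemma}

\begin{proof}
(a) Since $w_j$ is symmetric and homogeneous of degree $q$, there is an integer $c$ such that $w_j - c s_q$ lies in $R = \mathbb Z[s_1, \ldots, s_{q-1}]$. The polynomials $w_0, \ldots, w_{j-1}$ have degree less than $q$, so they lie in $R$ as well. Thus the left side of~\eqref{e.ghost} lies in $qc s_q + R$. By Newton's identities, the right side lies in $(-1)^{q-1} q s_q + R$. Hence $c = (-1)^{q-1}$.

\smallskip
(b) The morphism $(s_1, \ldots, s_n) \colon \mathbb A^n \to \mathbb A^n$ is finite and surjective. By part (a), $X_m$ is the preimage of a closed subvariety $Z$ whose equations express each of the coordinates $s_1, s_p, \ldots, s_{p^{m-1}}$ as a polynomial in the coordinates of smaller index. Projection to the other $n-m$ coordinates identifies $Z$ with $\mathbb A^{n-m}$, and part (b) follows.
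\end{proof}

For example, if $p = 2$, then $X_2$ is the quadric $s_1 = s_2 = 0$ studied in~\cite{er}, and $X_3$ is given by $s_1 = s_2 = s_4 = 0$. If $p = 3$, then $X_2$ is the cubic $s_1 = s_3 = 0$.

\section{Reduction to $X_m$}
\label{sect.reduction}

The main step in the proof of Theorem~\ref{thm.main} is the following proposition.

\begin{proposition} \label{prop.reduction}
Let $k$ be a field of characteristic $p$, let $m \geqslant 3$ and let $n \geqslant d_m + 2$. Then there is an $\Sym_n$-equivariant rational map
\[ \phi = (\beta_1, \ldots, \beta_n) \colon \mathbb A^n \dashrightarrow X_m \]
whose components $\beta_i \in k(x_1, \ldots, x_n)$ are pairwise distinct.
\end{proposition}

We will obtain $\phi$ from a Tschirnhaus transformation written in Hermite's form $h(t)/f'(t)$.

\begin{lemma} \label{lem.trace}
Let $F$ be a perfect field of characteristic $p$, let $m \geqslant 1$, and let $f \in F[t]$ be a monic separable polynomial of degree $n \geqslant d_m + 2$, with roots $x_1, \ldots, x_n$ in a splitting field $\Omega$. Then there is a non-zero polynomial $h \in F[t]$ of degree at most $d_m$ such that
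\[ \sum_{i=1}^n \Big[ \frac{h(x_i)}{f'(x_i)} \Big] \in p^m W(F). \]
\end{lemma}

The proof is an induction in which we keep track of many sums at once. We first set up the notation. Let $E = F[t]/(f)$ and let $x \in E$ be the class of $t$. For $y \in E$, let $y^{(i)} \in \Omega$ be the image of $y$ under the $F$-algebra homomorphism that sends $x$ to $x_i$.

For $G = (G_0, G_1, \ldots) \in W(F[t])$ and $c \in \Omega$, write $G(c) = (G_0(c), G_1(c), \ldots)$. The map $G \mapsto G(c)$ is a ring homomorphism $W(F[t]) \to W(\Omega)$. Given $y, z \in E$, set
\[ \Lambda_{y,z}(G) = \sum_{i=1}^n \, [y^{(i)}] \cdot G(z^{(i)}) . \]
The group $\Gal(\Omega/F)$ permutes the terms of this sum, so all components of the sum lie in $F$. We thus have a $W(F)$-linear map $\Lambda_{y,z} \colon W(F[t]) \to W(F)$. For an integer $d \geqslant 0$, let
\[ P_d = \{ \, G \in W(F[t]) \mid \deg(G_r) \leqslant p^r d \text{ for all } r \geqslant 0 \, \} , \]
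where $\deg(0) = - \infty$. We say that the pair $(y, z)$ is {\em of type $(j, d)$} if
\[ \Lambda_{y,z}(P_d) \subset p^j W(F). \]
The next lemma increases $j$ at the cost of decreasing $d$.

\begin{lemma} \label{lem.step}
Let $j \geqslant 1$ and $d \geqslant 0$. Suppose that $(y, z)$ is of type $(j, \, p(2d+1))$. Then there is a non-zero polynomial $g \in F[t]$ of degree at most $d+1$ such that $(y \, g(z^p), \, z^p)$ is of type $(j+1, d)$.
\end{lemma}

\begin{proof}
Set $N = 2d+1$, $\Lambda = \Lambda_{y,z}$ and $\Lambda' = \Lambda_{y,z^p}$. For $G \in W(F[t])$, write $G(t^p)$ for the vector $(G_0(t^p), G_1(t^p), \ldots)$, so that $\Lambda'(G) = \Lambda(G(t^p))$. If $G \in P_N$, then $G(t^p) \in P_{pN}$. Our hypothesis therefore gives
\begin{equation} \label{e.step1}
\Lambda'(G) \in p^j W(F) \quad \text{for every } G \in P_N .
\end{equation}

We claim that one more power of $p$ is gained when the initial component vanishes:
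\begin{equation} \label{e.step2}
\Lambda'(G) \in p^{j+1} W(F) \quad \text{for every } G \in P_N \text{ with } G_0 = 0 .
\end{equation}
Indeed, since $F$ is perfect, for each $r \geqslant 0$ there is a polynomial $H_r \in F[t]$ such that $H_r(t)^p = G_{r+1}(t^p)$. Its degree is $\deg(G_{r+1}) \leqslant p^r \cdot pN$. Hence $H = (H_0, H_1, \ldots)$ lies in $P_{pN}$. By (W3), $G(t^p) = pH$. Thus $\Lambda'(G) = p \Lambda(H) \in p^{j+1} W(F)$, which proves the claim.

By (W4), the quotient $M = p^j W(F)/p^{j+1} W(F)$ is a one-dimensional vector space over $F$, on which $c \in F$ acts as multiplication by $[c]$. In view of~\eqref{e.step1}, we may define a map on polynomials of degree at most $N$ by
\[ \lambda \colon F[t]_{\leqslant N} \to M, \qquad \lambda(u) = \Lambda'([u]) \bmod p^{j+1} . \]
Writing $G = [G_0] + (0, G_1, G_2, \ldots)$ and applying~\eqref{e.step2} to the second term, we find that
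\begin{equation} \label{e.step3}
\Lambda'(G) \bmod p^{j+1} = \lambda(G_0) \quad \text{for every } G \in P_N .
\end{equation}

The map $\lambda$ is $F$-linear. It commutes with scalars because $[cu] = [c][u]$. To check additivity, let $u, v \in F[t]_{\leqslant N}$. By~\eqref{e.w} in two variables, the $r$th component of $[u] + [v]$ is a homogeneous polynomial of degree $p^r$ in $u$ and $v$. So $[u] + [v]$ lies in $P_N$, and its initial component is $u + v$. Now~\eqref{e.step3} gives $\lambda(u) + \lambda(v) = \lambda(u+v)$.

Consequently,
\begin{equation} \label{e.system}
\lambda(g) = \lambda(tg) = \ldots = \lambda(t^d g) = 0
\end{equation}
is a system of $d+1$ homogeneous linear equations in the $d+2$ coefficients of $g \in F[t]_{\leqslant d+1}$. Let $g$ be a non-zero solution, and let $G \in P_d$. By (W2), the vector $[g] G = (g G_0, g^p G_1, \ldots)$ lies in $P_{2d+1} = P_N$. Since $\deg(G_0) \leqslant d$, the equations~\eqref{e.system} give $\lambda(g G_0) = 0$. By~\eqref{e.step3},
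\[ \Lambda_{y g(z^p), \, z^p}(G) = \Lambda'([g] G) \in p^{j+1} W(F), \]
as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.trace}]
For $j = 0, 1, \ldots, m-1$ we construct a non-zero polynomial $h_j \in F[t]$ such that
\begin{equation} \label{e.induction}
\Big( \frac{h_j(x)}{f'(x)}, \; x^{p^j} \Big) \text{ is of type } (j+1, \, d_{m-j})
\qquad \text{and} \qquad
\deg(h_j) + p^j d_{m-j} \leqslant d_m .
\end{equation}
Here $f'(x)$ is invertible in $E$ because $f$ is separable.

Take $h_0 = 1$. If $u \in F[t]$ has degree at most $n-2$, then the coefficient of $t^{n-1}$ in the Lagrange interpolation formula for $u$ yields Euler's identity
\[ \sum_{i=1}^n \frac{u(x_i)}{f'(x_i)} = 0 . \]
For $G \in P_{d_m}$, the initial component of $\Lambda_{1/f'(x), \, x}(G)$ is this sum with $u = G_0$. It vanishes because $d_m \leqslant n-2$. This proves~\eqref{e.induction} for $j = 0$.

Suppose that $1 \leqslant j \leqslant m-1$ and that $h_{j-1}$ has been constructed. Since $d_{m-j+1} = p(2d_{m-j} + 1)$, Lemma~\ref{lem.step} applies to the pair $(h_{j-1}(x)/f'(x), \, x^{p^{j-1}})$ with $d = d_{m-j}$. Let $g$ be the polynomial it provides, and set $h_j(t) = h_{j-1}(t) \, g(t^{p^j})$. Then $h_j \neq 0$, and the first condition in~\eqref{e.induction} holds. So does the second:
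\[ \deg(h_j) + p^j d_{m-j} \leqslant \deg(h_{j-1}) + p^j (2 d_{m-j} + 1) = \deg(h_{j-1}) + p^{j-1} d_{m-j+1} \leqslant d_m . \]

Finally, set $h = h_{m-1}$. Then $\deg(h) \leqslant d_m$, and the pair $(h(x)/f'(x), \, x^{p^{m-1}})$ is of type $(m, 0)$. Applying this to $G = [1] \in P_0$ completes the proof.
\end{proof}

\begin{remark} \label{rem.limit}
By Lemma~\ref{lem.Xm}(a), the equation $w_j = 0$ eliminates the coefficient of index $p^j$. A polynomial of degree $n$ has only $1 + \lfloor \log_p n \rfloor$ such coefficients. One might try to save more by imposing $\Tr(\alpha^d) = 0$ on the new root $\alpha$, for some $d$ which is not a power of $p$. For infinitely many $n$ this is impossible, as the following standard example shows; cf.~\cite{hj}.

Let $\ell \neq p$ be a prime divisor of $d$. Let $E = k(u_1, \ldots, u_s)$ and $F = k(u_1^\ell, \ldots, u_s^\ell)$, where the $u_i$ are independent variables. Then $E/F$ is separable of degree $n = \ell^s$. The trace of a monomial $\mu$ is $n \mu$ if all exponents of $\mu$ are divisible by $\ell$, and is $0$ otherwise. Any non-zero $\alpha \in E$ becomes a polynomial after multiplication by a suitable element of $F^*$. The lexicographically largest monomial of $\alpha^d$ then has all exponents divisible by $\ell$, so $\Tr_{E/F}(\alpha^d) \neq 0$. This limits normal forms of this particular shape. It does not give a lower bound on $\ed_k(\Sym_n)$.
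\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop.reduction}]
Let $L = k(x_1, \ldots, x_n)$ be the function field of $\mathbb A^n$, let $K = L^{\Sym_n}$, and let
\[ f(t) = (t - x_1) \cdots (t - x_n) \in K[t]. \]
Let $F$ be the perfect closure of $K$ in an algebraic closure of $L$, and let $\Omega = FL$. Since $L/K$ is Galois and $F/K$ is purely inseparable, $\Gal(\Omega/F) = \Sym_n$. Choose $h \in F[t]$ as in Lemma~\ref{lem.trace} and set $\alpha_i = h(x_i)/f'(x_i)$. Then $\sigma(\alpha_i) = \alpha_{\sigma(i)}$ for every $\sigma \in \Sym_n$. By~\eqref{e.criterion}, the point $(\alpha_1, \ldots, \alpha_n)$ lies on $X_m$.

We claim that the $\alpha_i$ are pairwise distinct. If two of them coincide, then they all have the same value $c$, because $\Sym_n$ is doubly transitive. The polynomial $h - cf'$ then has $n$ distinct roots and degree less than $n$. Hence $h = cf'$, and $c \neq 0$ since $h \neq 0$. Now
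\[ f'(t) = n t^{n-1} - (n-1) s_1 t^{n-2} + \ldots \]
has degree at least $n-2$, since $p$ cannot divide both $n$ and $n-1$. As $\deg(h) \leqslant d_m \leqslant n-2$, it follows that $n = d_m + 2$.

On the other hand, \eqref{e.criterion} now reads $n[c] \in p^m W(\Omega)$, and $[c]$ is a unit. Thus $p^m$ divides $n$. Since $m \geqslant 3$, formula~\eqref{e.dm} shows that $p^3$ divides $2 + p + 2p^2$. This forces $p = 2$, and then $8$ divides $12$. This contradiction proves the claim.

It remains to descend from $\Omega$ to $L$. Choose a power $q$ of $p$ such that the $q$th powers of all coefficients of $h$ lie in $K$, and set $\beta_i = \alpha_i^q$. The $\beta_i$ lie in $L$, are pairwise distinct, and satisfy $\sigma(\beta_i) = \beta_{\sigma(i)}$ for every $\sigma \in \Sym_n$. Since $w_j$ has integer coefficients,
\[ w_j(\beta_1, \ldots, \beta_n) = w_j(\alpha_1, \ldots, \alpha_n)^q = 0 \qquad (0 \leqslant j \leqslant m-1). \]
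So $\phi = (\beta_1, \ldots, \beta_n)$ has the required properties.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{thm.main}}
\label{sect.conclusion}

The map $\phi$ saves $m$ parameters. Since $X_m$ is a cone, we can save one more by passing to projective space.

\begin{proposition} \label{prop.conclusion}
In the setting of Proposition~\ref{prop.reduction}, let $Y$ be the closure of the image of the $\Sym_n$-equivariant rational map $(\beta_1 : \ldots : \beta_n) \colon \mathbb A^n \dashrightarrow \mathbb P^{n-1}$. Then

\smallskip
(a) the action of $\Sym_n$ on $Y$ is faithful, and

\smallskip
(b) $\dim(Y) \leqslant n - m - 1$.
\end{proposition}

\begin{proof}
The $\beta_i$ are distinct and are permuted transitively by $\Sym_n$, so none of them is zero. The variety $Y$ is absolutely irreducible, and its function field is the subfield of $k(x_1, \ldots, x_n)$ generated over $k$ by the ratios $\beta_i/\beta_j$.

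\smallskip
(a) We have $n \geqslant d_3 + 2 \geqslant 12$, so every non-trivial normal subgroup of $\Sym_n$ contains the $3$-cycle $(1, 2, 3)$. This cycle sends $\beta_1/\beta_4$ to $\beta_2/\beta_4$, which is a different element of $k(Y)$. Hence the kernel of the action is trivial.

\smallskip
(b) The variety $Y$ lies in the projectivization of the cone $X_m$. Since $p^{m-1} \leqslant d_m < n$, Lemma~\ref{lem.Xm}(b) shows that this projectivization has dimension $n - m - 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
(a) By Proposition~\ref{prop.conclusion}, the map $\mathbb A^n \dashrightarrow Y$ is a compression onto a variety of dimension at most $n-m-1$. Now apply Proposition~\ref{prop.prelim}.

\smallskip
(b) Set $m = 1 + \lfloor \log_{2p} n \rfloor$. We must show that $\ed_k(\Sym_n) \leqslant n-m-1$. For $m \leqslant 2$ this follows from the upper bound in~\eqref{e.br}. For $m \geqslant 3$ we have $n \geqslant (2p)^{m-1} \geqslant 16$, and~\eqref{e.dm} gives
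\[ d_m + 2 \leqslant \frac{p}{2p-1} \, (2p)^{m-1} + 2 \leqslant \frac{2n}{3} + 2 \leqslant n . \]
So part (a) applies.
\end{proof}

\end{document}
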